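\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[reqno,tbtags]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\RR}{\mathbb R}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\wt}{\widetilde}
\newcommand{\So}{S_{\mathrm o}}
\newcommand{\Se}{S_{\mathrm e}}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}
\title{Neumann eigenvalues of triangles: finite determination and its exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $N_0$ such that two triangles
with the same first $N_0$ Neumann eigenvalues are congruent, unless one is
isosceles and the other is its half. The exception does occur: as the apex
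angle $\theta$ tends to zero, the number of eigenvalues needed to identify
an isosceles triangle is asymptotic to $1/\theta$. We also show that the
first three positive eigenvalues fail to determine a triangle on a nonempty
open set of triangles. The proofs transfer thin triangles conformally to a
fixed strip and follow their eigenvalues up to fifth order in the small
angles.
\end{abstract}

\medskip
\noindent\textit{Keywords.} Neumann eigenvalue; Triangle;
Inverse spectral problem; Thin-domain asymptotics
\par\smallskip
\noindent\textit{2020 Mathematics Subject Classification.} 58J53; 35P15; 35R30

\section{Introduction and main results}

This paper asks how many Neumann eigenvalues are needed to identify a
triangle. We list the spectrum with multiplicities as
$0=\mu_1<\mu_2\le\cdots$, and write $j_{\nu,n}$ for the $n$th positive zero
of the Bessel function $J_\nu$. The whole spectrum is enough. Durso
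\cite{Durso} proved this for the Dirichlet problem, and the heat-trace proof
of Grieser and Maronna \cite{GM} works for both boundary conditions.
Since a triangle has three parameters, one expects far less to suffice.
Chang and DeTurck \cite{CD} showed that finitely many Dirichlet eigenvalues
do, in a number that depends on the triangle. The question of a uniform
bound is recorded in \cite{GO}. The possibility that three eigenvalues
suffice was raised by Laugesen and Siudeja in their study of Neumann tones
\cite{LSmax}. Antunes and Freitas \cite{AF} conjectured this for the first
three Dirichlet eigenvalues; see also \cite[Conjecture 6.46]{LSchapter}.
G\'omez-Serrano and Orriols \cite{GO} proved that the first, second and
fourth do not suffice. Here we answer both the uniform question and the
question of the first three eigenvalues for the Neumann condition.

Let $T_\theta$ be the isosceles triangle with unit equal sides and apex
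angle $\theta\in(0,\pi)$. Its axis cuts it into two copies of a right
triangle $T_\theta^+$, which we call its \emph{half}. The symmetric part of
the Neumann spectrum of $T_\theta$ is the Neumann spectrum of $T_\theta^+$.
Dai, Sun and Zhang \cite[Section 4]{DSZ} observe that any fixed number of
low eigenvalues of $T_\theta$ are symmetric when $\theta$ is small. It
follows that no fixed number of Neumann eigenvalues determines all
triangles. Our main result says that this is the only obstruction.

\begin{theorem}\label{thm:main}
There is an integer $N_0$ with the following property. If two triangles
$T$ and $\wt T$ satisfy $\mu_k(T)=\mu_k(\wt T)$ for $1\le k\le N_0$, then
either they are congruent, or one is isosceles and the other is congruent
to its half.
\end{theorem}

In particular, $N_0$ eigenvalues determine every triangle that is neither
isosceles nor right-angled, and $N_0$ eigenvalues together with the area
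determine every triangle. The proof is by contradiction and gives no
numerical value for $N_0$.

The difficulty lies in thin triangles. Their low Neumann eigenvalues
converge to those of a one-dimensional problem \cite{HM} that has forgotten
the thickness. For thin rectangles and circular sectors the loss is exact,
since the low spectrum does not depend on the width at all. For triangles
the first correction does not help. By \cite[Theorem 1.2]{DSZ},
\[
\mu_{n+1}(T_\theta)=j_{1,n}^2\left(1+\theta^2/6\right)+O_n(\theta^4),
\]
and this correction cannot be told apart from a dilation.
Proposition~\ref{prop:needle} below shows that the angle first becomes
audible at fifth order:
\[
\log\frac{\sqrt{\mu_{n+1}(T_\theta)}}{j_{1,n}}
=d(\theta)-\frac{\zeta(5)}{16}\left(\frac\theta\pi\right)^5j_{1,n}^2
+o(\theta^5),
\]
where $d(\theta)$ does not depend on $n$. To prove exact uniqueness we need
such expansions for every way in which a triangle can collapse, together
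with their derivatives in the shape parameters.

We obtain them on a fixed strip, where the angles enter holomorphically.
For a triangle with one angle much smaller than the others, the low
spectrum is encoded exactly by one holomorphic function. Common eigenvalues
of two such triangles are zeros of a difference of these functions, so
Hurwitz's theorem applies. Near the thin isosceles triangles, the limiting
function has square-root singularities whose positions record the width.
A symmetric triangle lacks every second singularity. This is why it can
imitate a triangle of half its width, and no other.

Several ingredients come from earlier work. For nondegenerate triangles we
use the Noetherian idea of Chang and DeTurck \cite{CD}. The separation into
slice averages, and monotonicity in $t$ of the anisotropic energy
$E_x+tE_y$, are the tools of \cite{DSZ}. Schwarz--Christoffel weights were
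used to expand eigenvalues of polygons by Molinari \cite{Mol}. The
description of a thin domain through scattering at its ends is standard;
see Grieser \cite{Gr}.

The exceptional triangles can be described precisely. Let $\NN(T)$ be the
least $N$ such that $\mu_1,\dots,\mu_N$ determine $T$ among triangles, up
to congruence.

\begin{theorem}\label{thm:count}
For all sufficiently small $\theta$ we have
$\NN(T_\theta)=\NN(T_\theta^+)$, and $\theta\,\NN(T_\theta)\to1$ as
$\theta\downarrow0$. For each $\theta_0>0$, the function $\NN$ is bounded
on the triangles that are not similar to any $T_\theta$ or $T_\theta^+$
with $\theta<\theta_0$.
\end{theorem}

With only three positive eigenvalues, the failure is not confined to these
two families.

\begin{theorem}\label{thm:three}
If $\theta$ is sufficiently small, then every triangle close enough to
$T_\theta$ has the same $\mu_2,\mu_3,\mu_4$ as some triangle not congruent
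to it. In particular, $N_0\ge5$.
\end{theorem}

Section~\ref{sec:strip} sets up the problem on the strip.
Section~\ref{sec:proof} derives the thin-triangle expansions and proves
Theorem~\ref{thm:main}. Section~\ref{sec:halves} proves
Theorems~\ref{thm:count} and~\ref{thm:three}. The integrals needed for the
expansions are computed in Appendix~\ref{app}.

\section{A fixed reference strip}\label{sec:strip}

Write the angles of a triangle as $\pi a\le\pi b\le\pi(1-a-b)$, and set
\[
c=a+b,\qquad \tau=1-a-2b,\qquad \omega_n=\sqrt{\mu_{n+1}}.
\]
Thus $\pi\tau$ is the difference of the two larger angles. Let
$\Sigma=\RR\times(0,\pi)$ and $z=x+iy$. We use two Schwarz--Christoffel maps
onto a triangle with these angles:
\begin{align*}
\text{chart I:}\quad &f'(z)=e^{az}(1+e^z)^{-c}
&&\text{on }\Sigma,\\
\text{chart II:}\quad &f'(z)=e^{az}(1-e^z)^{\tau-a}(1+e^z)^{-\tau-a}
&&\text{on }\Sigma\cap\{x<0\}.
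\end{align*}
The vertices correspond to $-\infty,+\infty,i\pi$ in chart I, and to
$-\infty,i\pi,0$ in chart II. Put $\rho=|f'|^2$, extended evenly in $x$ in
chart II. The eigenvalue equation becomes
\begin{equation}\label{eq:pde}
-\Delta u=\Lambda\rho u\ \text{ in }\Sigma,\qquad
u_y=0\ \text{ on }\partial\Sigma,
\end{equation}
with $u$ even in $x$ in chart II. Here $\Lambda$ is the eigenvalue times a
factor that depends only on the triangle.

Let $\rho_0(x)=e^{2ax}$ for $x<0$. For $x>0$, let $\rho_0(x)=e^{-2bx}$ in
chart I and $\rho_0(x)=e^{-2ax}$ in chart II. Then $\rho=\rho_0e^{2h}$, where
\begin{equation}\label{eq:h}
h=\sum_{\nu\ge1}h_\nu e^{-\nu|x|}\cos\nu y,\qquad
h_\nu=\begin{cases}
(-1)^\nu c/\nu&\text{in chart I},\\
-2\tau/\nu&\text{in chart II, $\nu$ odd},\\
2a/\nu&\text{in chart II, $\nu$ even}.
\end{cases}
\end{equation}
These formulas make sense for complex parameters. We always assume
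$\re a\ge0$, and also $\re b\ge0$ in chart I, so that $|\rho_0|\le1$. Set
\[
V=\rho-\rho_0,\qquad \|V\|_*=\|e^{|x|/2}V\|_{L^2(\Sigma)}.
\]
This norm is locally bounded for $\re c<1/2$ in chart I, and for small
$(a,\tau)$ in chart II. We use the charts only in these ranges.

Denote the average of $F$ over the slice $\{x\}\times(0,\pi)$ by
$\overline F(x)$, and put $\langle F_1,F_2\rangle=\pi^{-1}\int_\Sigma F_1F_2$.
Let $\phi_0,\phi_1$ solve
\begin{equation}\label{eq:ode}
-\psi''=\Lambda\rho_0\psi\quad\text{on }\RR
\end{equation}
with Cauchy data $(1,0)$ and $(0,1)$ at $x=0$. For small $\Lambda$ define
\begin{align*}
\GG F={}&-\frac12\int_\RR\operatorname{sgn}(x-x')
\bigl(\phi_1(x)\phi_0(x')-\phi_0(x)\phi_1(x')\bigr)\overline F(x')\dd x'\\
&+(-\Delta-\Lambda\rho_0)^{-1}(F-\overline F).
\end{align*}
The inverse is taken on functions with zero slice averages, with the Neumann
condition. On such functions $-\Delta\ge1$. Thus
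$(-\Delta-\Lambda\rho_0)\GG F=F$.

\begin{lemma}\label{lem:junction}
Suppose $\|V\|_*\le A$. There is $\delta(A)>0$ such that the following holds
for $|\Lambda|<\delta(A)$. The solutions of \eqref{eq:pde} with
$u=O(e^{|x|/8})$ are in linear bijection with $(\alpha,\beta)\in\mathbb C^2$.
They satisfy $u=\psi_\pm(x)+O(e^{-|x|/4})$ as $x\to\pm\infty$, where
$\psi_\pm$ solve \eqref{eq:ode} and
\begin{equation}\label{eq:jump}
\psi_\pm(0)=\alpha\pm\frac\Lambda2(K_{10}\alpha+K_{11}\beta),\qquad
\psi_\pm'(0)=\beta\mp\frac\Lambda2(K_{00}\alpha+K_{01}\beta).
\end{equation}
The coefficients are bounded and holomorphic in $\Lambda$ and in the
parameters. They are continuous up to $a=0$, and
\begin{equation}\label{eq:K}
K_{il}=\langle\phi_i,V\phi_l\rangle
+\Lambda\langle\phi_i,V\GG(V\phi_l)\rangle+O(\|V\|_*^3).
\end{equation}
If $\rho$ is even in $x$, then $K_{01}=K_{10}=0$. In that case $\beta=0$
gives the even solutions and $\alpha=0$ the odd ones.
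\end{lemma}

\begin{proof}
Consider the spaces $\mathcal X=e^{|x|/8}L^\infty(\Sigma)$ and
$\mathcal Y=e^{-|x|/4}L^2(\Sigma)$. Multiplication by $V$ maps $\mathcal X$
to $\mathcal Y$ with norm at most $\|V\|_*$. Since $|\rho_0|\le1$, for small
$\Lambda$ the kernel in the first part of $\GG$ is bounded by
$Ce^{|x-x'|/16}$, and $|\phi_i|\le Ce^{|x|/16}$. The weight of $\mathcal Y$
has logarithmic derivative of modulus $1/4$, while $-\Delta\ge1$ on
functions with zero slice averages. Hence the second part of $\GG$ maps
$\mathcal Y$ boundedly into $e^{-|x|/4}L^\infty$, by weighted energy
estimates and the local embedding $H^2\subset L^\infty$. So
$\GG:\mathcal Y\to\mathcal X$ is bounded, and
\[
u=\alpha\phi_0+\beta\phi_1+\Lambda\GG(Vu)
\]
has a unique solution in $\mathcal X$, given by a Neumann series. It solves
\eqref{eq:pde}.

Conversely, let $u\in\mathcal X$ solve \eqref{eq:pde}. Then
$u-\Lambda\GG(Vu)$ lies in $\mathcal X$ and solves the equation with weight
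$\rho_0$. For $\nu\ge1$, its coefficient $\phi$ of $\cos\nu y$ satisfies
$\phi=(\Lambda/2\nu)\,e^{-\nu|x|}*(\rho_0\phi)$. This is a contraction in
$e^{|x|/8}L^\infty(\RR)$, so $\phi=0$. Hence $u-\Lambda\GG(Vu)$ solves
\eqref{eq:ode}.

As $x\to\pm\infty$, replacing $\operatorname{sgn}(x-x')$ by $\pm1$ causes an
error $O(e^{-|x|/4})$. This gives \eqref{eq:jump} with
$K_{il}=\langle\phi_i,V(1-\Lambda\GG V)^{-1}\phi_l\rangle$, and
\eqref{eq:K} follows. Holomorphy and continuity hold term by term in the
uniformly convergent series, the latter by dominated convergence. If $\rho$
is even, then $\GG$ and $V$ preserve parity.
\end{proof}

For real parameters, eigenfunctions of the triangle correspond exactly to
bounded solutions of \eqref{eq:pde}. Indeed, eigenfunctions are bounded. A
bounded solution has finite Dirichlet integral by Caccioppoli's inequality,
and the vertices have zero capacity. The second Bessel solution $Y_0$ is
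unbounded at the ends of the strip. Therefore a small $\Lambda=k^2>0$ is an
eigenvalue in chart I if and only if some nonzero solution satisfies
\begin{equation}\label{eq:ends}
\psi_-\propto J_0(ke^{ax}/a)\ \text{ on }x<0,\qquad
\psi_+\propto J_0(ke^{-bx}/b)\ \text{ on }x>0.
\end{equation}
In chart II, the even solution must satisfy the first of these conditions.
All these eigenvalues are simple, because $\psi_-$ determines
$(\alpha,\beta)$ when $\Lambda$ is small.

The next lemma is proved in Appendix~\ref{app}. Set
\[
\So(\xi)=\sum_{\nu\text{ odd}}\frac1{\nu^4\sqrt{\nu^2-\xi}},\qquad
\Se(\xi)=\sum_{\nu\ge2\text{ even}}\frac1{\nu^4\sqrt{\nu^2-\xi}}.
\]

\begin{lemma}\label{lem:K}
In chart I, as $(a,b,\Lambda)\to0$, we have $K_{il}=O(c^2)$ and
\[
K_{00}=c^2\bigl(\zeta(3)+o(1)\bigr),\qquad
K_{11}=c^2\bigl(\tfrac12\zeta(5)+o(1)\bigr).
\]
In chart II, $K_{00}$ is even in $\tau$. As $(a,\tau)\to0$, uniformly for
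$\Lambda$ in a small disc, $K_{00}=O(|a|^2+|\tau|^2)$ and
\[
K_{00}(\Lambda)-K_{00}(0)
=4\Lambda\bigl(\tau^2\So(\Lambda)+a^2\Se(\Lambda)\bigr)+o(|a|^2+|\tau|^2).
\]
\end{lemma}

Below, a small positive parameter is said to vary \emph{in a sector} if it
takes small complex values with argument in a fixed small interval around
zero. An expansion that is uniform in a sector can be differentiated on the
positive axis, by Cauchy's estimate.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

A sequence of triangles degenerates when $a\to0$. Put $r=a/c\in(0,1/2]$. If
$r$ stays away from zero, two angles vanish at comparable rates, and we call
the triangles \emph{flat}. If $r\to0$, we call them \emph{needles}. We first
derive the expansions in these two cases, and then compare pairs of
triangles.

\subsection{Flat triangles}

Let $\Theta$ be the odd analytic function on $\RR$ with
$\tan\Theta=J_1/J_0$. Bessel's equation and the standard asymptotics give
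\begin{equation}\label{eq:phase}
\Theta'(x)=1-\frac{\sin2\Theta(x)}{2x},\qquad
\Theta(x)=x-\frac\pi4+o(1)\quad(x\to+\infty).
\end{equation}
Also $\Theta'>0$. This is clear for $x>1/2$, and follows from $J_1/J_0<x$
for $0<x\le1/2$. For $0\le r<1$, define $\Omega_n(r)$ and $\Theta_n$ by
\begin{equation}\label{eq:limit}
\Theta(r\Omega_n)+\Theta\bigl((1-r)\Omega_n\bigr)=n\pi,\qquad
\Theta_n=\Theta(r\Omega_n).
\end{equation}
Then $\Omega_n(0)=j_{1,n}$, and $\Omega_n(r)\sim n\pi$ as $n\to\infty$. By
\eqref{eq:phase}, the derivative of the left side of \eqref{eq:limit} with
respect to $\Omega_n$ equals $1$ at the root. Implicit differentiation gives
\begin{equation}\label{eq:dr}
\Omega_n'(r)=\frac{\sin2\Theta_n}{2r(1-r)}.
\end{equation}
For $0<r<1/2$ we have $0<\Theta_1<\pi/2$. Hence $\Omega_1$ increases
strictly on $[0,1/2]$.

\begin{proposition}\label{prop:flat}
Fix $n$ and $r_0\in(0,1/2]$, and put $m=\zeta(3)c^3$. For $r$ near $r_0$ and
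small $m$, the triangle with $a=rc$, $b=(1-r)c$ has
$\omega_n=\Omega_n(r,m)$ after a dilation that does not depend on $n$. The
function $\Omega_n(r,m)$ is holomorphic for $r$ in a disc and $m$ in a
sector. Uniformly there,
\begin{equation}\label{eq:flat}
\log\Omega_n(r,m)=\log\Omega_n(r)-m\bigl(r(1-r)\cos^2\Theta_n+o(1)\bigr)
\quad\text{as }m\to0.
\end{equation}
Moreover, for $l\ge1$,
\begin{equation}\label{eq:odd}
\Omega_{2l-1}(1/2,m)
=2j_{0,l}\left(1-\frac{\zeta(5)}{32}j_{0,l}^2c^5+o(c^5)\right).
\end{equation}
\end{proposition}

\begin{proof}
Use chart I, and write $k=cr(1-r)\Omega$ with $\Omega$ bounded. By
\eqref{eq:jump} and Lemma~\ref{lem:K}, the map $\psi_-\mapsto\psi_+$ has the
matrix
\[
\begin{pmatrix}1&0\\-kK_{00}&1\end{pmatrix}+O(c^4)
\]
in the coordinates $(\psi(0),\psi'(0)/k)$. Put $x_1=(1-r)\Omega$ and
$x_2=r\Omega$. The two functions in \eqref{eq:ends} have coordinates
$(J_0(x_1),-J_1(x_1))$ and $(J_0(x_2),J_1(x_2))$. The positive eigenvalues
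therefore correspond to the positive zeros of a holomorphic function
\[
D(\Omega)=J_1(x_1)J_0(x_2)+J_0(x_1)J_1(x_2)
+m\,r(1-r)\,\Omega J_0(x_1)J_0(x_2)+o(m),
\]
and $D(0)=0$. For real arguments, the first two terms sum to
$\mathcal A\sin(\Theta(x_1)+\Theta(x_2))$, and
$J_0(x_1)J_0(x_2)=\mathcal A\cos\Theta(x_1)\cos\Theta(x_2)$, with the same
$\mathcal A>0$. So the nonnegative zeros of the limit function are
$0,\Omega_1(r),\Omega_2(r),\dots$, all simple. Rouch\'e's theorem and the
implicit function theorem give the labeling and \eqref{eq:flat}.

For $r=1/2$ the weight is even. The odd solution has
$\psi_+(0)=\Lambda K_{11}/2$ and $\psi_+'(0)=1$. With $x=\Omega/2$ and
$k=cx/2$, condition \eqref{eq:ends} reads
\[
J_0(x)=\tfrac12k^3K_{11}J_1(x)
=\left(\frac{\zeta(5)}{32}+o(1)\right)c^5x^3J_1(x).
\]
Since $J_0'=-J_1$ and $\Omega_{2l-1}(1/2)=2j_{0,l}$, this gives
\eqref{eq:odd}.
\end{proof}

\subsection{Needles}

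Seen from its blunt end, a needle looks like a half-strip with a slanted
end. After an affine change of variables, this is
\[
\Pi=\{(X,Y):0<Y<1,\ X<Y\}.
\]
For $\kappa>0$ and $0<s<\infty$, set
\[
B(v)=\int_\Pi\bigl(v_X^2+s^2v_Y^2+\kappa^2v^2\bigr),\qquad
\Gamma(v)=\kappa\int_0^1e^{-\kappa Y}v(Y,Y)\dd Y.
\]
The form $B$ describes a half-strip of width $1/s$ whose end has horizontal
extent $1$. Let $w\in H^1(\Pi)$ solve $B(w,v)=\Gamma(v)$ for all
$v\in H^1(\Pi)$. Then $e^{-\kappa X}+w$ solves the homogeneous Neumann
problem. For $X<0$, the average of $w$ in $Y$ has the form
$R_s(\kappa)e^{\kappa X}$. For $s=\infty$ we make the same definitions with
$v$ and $w$ restricted to functions of $X$. Finally, set
\[
g_s(-\kappa^2)=-\frac1{2\kappa}\log R_s(\kappa).
\]
Thus the averaged solution is a multiple of $\cosh\kappa(X-g_s)$.

\begin{lemma}\label{lem:half}
For $0<s\le\infty$, the function $g_s$ is real analytic on $(-\infty,0)$,
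with limit $1/2$ at $0$ and limit $0$ at $-\infty$. At each point it
increases strictly with $s\in(0,\infty]$. For finite $s$ it is jointly
analytic, and
\begin{equation}\label{eq:ds}
0<s\,\partial_sg_s(-\kappa^2)\le1/\kappa.
\end{equation}
Also, $g_\infty(\xi)=\Theta(\sqrt\xi)/\sqrt\xi$.
\end{lemma}

\begin{proof}
Test the equation for $w$ with $e^{-\kappa|X|}$. The region $X<0$
contributes $\kappa R_s$. Integration by parts in $X$ shows that the region
$X>0$ contributes $\kappa R_s-\Gamma(w)$. Hence
\begin{equation}\label{eq:R}
2\kappa R_s=\tfrac12(1-e^{-2\kappa})+\mathcal B_s,\qquad
\mathcal B_s=\Gamma(w)=B(w)=\max_v\bigl(2\Gamma(v)-B(v)\bigr).
\end{equation}
In particular $R_s>0$. Analyticity follows from that of the coercive
problem. For $s=\infty$, the solution on $0<X<1$ is a multiple of
$I_0(\kappa(1-X))$. So $R_\infty=(I_0-I_1)/(I_0+I_1)$ evaluated at $\kappa$,
which is the stated formula for $g_\infty$.

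Dropping $s^2v_Y^2$ and maximizing on each horizontal line gives
$\mathcal B_s\le(1-e^{-2\kappa})/2$. Since also
$\mathcal B_s\ge\mathcal B_\infty\ge0$,
\[
\frac{1-e^{-2\kappa}}{4\kappa}\le R_\infty\le R_s
\le\frac{1-e^{-2\kappa}}{2\kappa}.
\]
The outer bounds give the limit at $-\infty$. Both $R_\infty$ and the upper
bound equal $1-\kappa+O(\kappa^2)$, which gives the limit at $0$.

Finally, $-s\,\partial_s\mathcal B_s=2s^2\int_\Pi w_Y^2\le2\mathcal B_s
\le4\kappa R_s$. The integral is positive. Otherwise $u=e^{-\kappa X}+w$
would be a function of $X$ with $u''=\kappa^2u$, and the condition on the
slanted end would give $u'=0$ on $(0,1)$. This would force $u=0$, which is
impossible. We obtain \eqref{eq:ds} and the strict monotonicity, including
the comparison with $s=\infty$.
\end{proof}

We write $F_1\equiv F_2$ if $F_1-F_2$ does not depend on the spectral
variable. Put
\[
s=\cot\pi b,\qquad\varsigma=\pi b\cot\pi b,
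\]
with $s=\infty$ and $\varsigma=1$ when $b=0$.

\begin{proposition}\label{prop:needle}
Consider needles with $b\to b_0\in[0,1/2]$. Put $\ell=a/b$ if $b_0<1/2$, and
$\ell=a$ if $b_0=1/2$, so that $\ell\to0$. There are uniformly bounded
holomorphic functions $G(\xi)$ on a fixed disc around $0$ such that, for
each fixed $n$, eventually
\begin{equation}\label{eq:needle}
\log\omega_n=d+\log j_{1,n}-\ell\,G(\ell^2j_{1,n}^2),
\end{equation}
where $d$ does not depend on $n$. The function $G$ is holomorphic in the
parameters, with $\ell$ in a sector, and has the following uniform behavior.
\begin{itemize}
\item[(a)] If $0<b_0<1/2$, then for $b$ in a complex neighborhood of $b_0$,
\[
G(\xi)\equiv\varsigma g_s(\varsigma^2\xi)+o(1)\quad\text{as }\ell\to0.
\]
In particular, $g_s(\xi)$ extends to a holomorphic function of $(\xi,s)$
near $\xi=0$.
\item[(b)] If $b_0=0$, put $m=\zeta(3)b^3$, with $b$ in a sector. As
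$(\ell,m)\to0$,
\[
G(\xi)=G_\ell(\xi)+m\bigl(\cos^2\Theta(\sqrt\xi)+o(1)\bigr),
\]
where $G_\ell$ does not depend on $m$ and tends to $g_\infty$.
\item[(c)] If $b_0=1/2$, then $G$ is holomorphic in $\sigma=\tau^2$ near
$0$. As $(a,\sigma)\to0$,
\[
G(\xi)\equiv2\xi\bigl(\sigma\So(\xi)+a^2\Se(\xi)\bigr)+o(|a|^2+|\sigma|).
\]
\end{itemize}
\end{proposition}

\begin{proof}
If $b_0<1/2$, use chart I, put $\lambda=b$, and take the solution with
$\psi_+=J_0(ke^{-bx}/b)$ on $x>0$. If $b_0=1/2$, use chart II, put
$\lambda=1$, and take the even solution. In both cases $\ell=a/\lambda$. Set
\[
\xi=\frac\Lambda{\lambda^2},\qquad
M(\xi)=\frac{\lambda\,\psi_-'(0)}{\Lambda\,\psi_-(0)}.
\]
By \eqref{eq:jump}, $M$ is holomorphic and uniformly bounded for $\xi$ in a
small fixed disc.

In the variable $X=\lambda x$, the function $\psi_-/\psi_-(0)$ on $x<0$ is
the restriction of the entire solution $\chi$ of
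\[
-\chi''=\xi e^{2\ell X}\chi,\qquad\chi(0)=1,\qquad\chi'(0)=\xi M.
\]
The function $\chi'(X)/\xi=M-\int_0^Xe^{2\ell X'}\chi\dd X'$ equals $M-X$
when $\xi=\ell=0$. For small $\xi$ and $\ell$ it therefore has a simple zero
$L$ near $M$, which is holomorphic in $(\xi,\ell,M)$. We have
\begin{equation}\label{eq:L}
L=M+O(M^2),\qquad
\tan(\sqrt\xi\,L)=\sqrt\xi\,M\quad\text{when }\ell=0.
\end{equation}
Write $L(\xi)$ for this zero with $M=M(\xi)$. Since $\ell$ is small, the
relation $G(\xi e^{2\ell L(\xi)})=L(\xi)$ defines $G$ on a smaller fixed
disc.

Now $\chi$ is proportional to $J_0(\sqrt\xi\,e^{\ell X}/\ell)$ exactly when
the derivative of the latter vanishes at $X=L$. So the eigenvalue condition
is $J_1(\sqrt\xi\,e^{\ell L}/\ell)=0$. For real parameters,
$\xi e^{2\ell L(\xi)}$ increases from $0$. Hence the $n$th positive
eigenvalue satisfies $\xi e^{2\ell L(\xi)}=\ell^2j_{1,n}^2$, which is
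\eqref{eq:needle}.

For (a), Lemma~\ref{lem:junction} shows that $G$ converges, as $\ell\to0$,
to the function $L$ computed at $a=0$. Let $b$ be real. At $a=0$, the map
$f$ of chart I can be normalized by $f(z)=z+O(e^x)$ as $x\to-\infty$. Its
image is a half-strip of width $\pi$ whose end has horizontal extent
$\pi s$. For small $\Lambda=-\kappa^2$, our solution is bounded near that
end. As $x\to-\infty$, it is a multiple of
\[
\cosh\kappa(\re f-L/b)+O(e^{x/4}).
\]
After a rigid motion and rescaling, it is thus a multiple of the solution
that defines $R_s$. Hence $L/b\equiv\pi s\,g_s(\pi^2s^2\Lambda)$, which
proves (a).

For (b), \eqref{eq:jump} and Lemma~\ref{lem:K} give
\[
M=\frac{J_1(\sqrt\xi)}{\sqrt\xi\,J_0(\sqrt\xi)}+bK_{00}+O(b^4)
=\frac{\tan\Theta(\sqrt\xi)}{\sqrt\xi}+m\bigl(1+o(1)\bigr).
\]
Let $G_\ell$ be the function built from the first term alone. By
\eqref{eq:L}, at $\ell=m=0$ we have $L=g_\infty$ and
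$\partial L/\partial M=\cos^2\Theta(\sqrt\xi)$. This proves (b).

For (c), \eqref{eq:jump} gives $M=K_{00}/2=O(|a|^2+|\sigma|)$. Thus
$G=M+o(|a|^2+|\sigma|)$ by \eqref{eq:L}, and Lemma~\ref{lem:K} applies.
\end{proof}

\subsection{The uniqueness argument}

We need two comparison lemmas. Call a sequence $F_N$ of holomorphic
functions on a fixed disc around $0$ \emph{level} if, for every $n$, there
are $n$ distinct points tending to $0$ at which $F_N$ takes a common value
for all large $N$.

\begin{lemma}\label{lem:level}
The locally uniform limit of a level sequence is constant. More generally,
let $F_N=\sum_{l=1}^{l_0}\epsilon_{N,l}F_{N,l}$ be level, where
$F_{N,l}\to F_l$ locally uniformly. If the $F_l$ are linearly independent
modulo constants, then all $\epsilon_{N,l}$ vanish for large $N$.
\end{lemma}

\begin{proof}
If a level sequence tends to $F$, then the common values tend to $F(0)$. By
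Hurwitz's theorem, $F-F(0)$ vanishes at $0$ to every order. If the second
assertion failed, we could divide by $\max_l|\epsilon_{N,l}|$ along a
subsequence and obtain a level sequence with a nonconstant limit.
\end{proof}

The second lemma adapts the argument of \cite{CD}.

\begin{lemma}\label{lem:compact}
Let $T_N$ and $\wt T_N$ converge to nondegenerate triangles, and suppose
their first $N$ Neumann eigenvalues agree. Then they are congruent for all
large $N$.
\end{lemma}

\begin{proof}
For a triangle with area $A$, perimeter $P$ and angles $\alpha_l$, the
Neumann heat trace satisfies
\[
\sum_ke^{-t\mu_k}=\frac A{4\pi t}+\frac P{8\sqrt{\pi t}}
+\sum_{l=1}^3\frac{\pi^2-\alpha_l^2}{24\pi\alpha_l}+o(1)
\quad\text{as }t\downarrow0;
\]
see \cite{NRS}. By \cite[Theorem 1]{GM}, the numbers $A$, $P$ and
$\sum_l1/\alpha_l$ determine a triangle. So isospectral triangles are
congruent.

Pull each triangle back affinely to a fixed one. The Rayleigh quotient
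becomes $\int Q\nabla v\cdot\nabla v/\int v^2$, with $Q$ a positive definite
matrix. After passing to a subsequence, the pairs $(Q,\wt Q)$ converge to a
pair $(Q_0,\wt Q_0)$ with equal spectra. Group the indices $k$ into clusters
on which $\mu_k(Q_0)$ is constant. For each cluster, the elementary
symmetric functions of the corresponding eigenvalues are analytic near
$Q_0$ and near $\wt Q_0$. Their differences generate an ideal in the
Noetherian ring of analytic germs at $(Q_0,\wt Q_0)$. Finitely many clusters
therefore generate this ideal.

Let $\mathcal Z$ be the local zero set of these generators, with the
congruent pairs removed. It is semianalytic. If the lemma fails, then
$(Q_0,\wt Q_0)$ lies in its closure for a suitable subsequence. The curve
selection lemma \cite{Loj} gives an analytic curve
$(Q(\epsilon),\wt Q(\epsilon))$, $|\epsilon|<\epsilon_0$, that passes through
this point at $\epsilon=0$ and lies in $\mathcal Z$ for $\epsilon>0$.
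Every germ in the ideal vanishes along the curve for small $\epsilon$.

By \cite[Theorem VII.3.9 and Remark VII.4.22]{Kato}, each of the two spectra
can be enumerated by functions analytic on $(-\epsilon_0,\epsilon_0)$. The
branches through any one cluster agree, as multisets, for small $\epsilon$.
They can therefore be paired so as to agree identically. Thus the two
triangles are isospectral, and hence congruent, for every $\epsilon$. This
contradicts the definition of $\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose the theorem is false. Then there are triangles $T_N,\wt T_N$ whose
first $N$ eigenvalues agree, which are not congruent, and which are not an
isosceles triangle and its half. They are not similar, since $\mu_2$ fixes
the scale. We pass to subsequences freely and usually omit the index $N$.
A tilde marks quantities that belong to $\wt T_N$.

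\medskip
\textbf{Step 1: the type of the limit.}
Normalize $\omega_1=1$, and assume that the angles and $r$ converge for both
sequences. If $a$ has a positive limit, the triangles converge, and
$\lim_N\omega_n$ grows like $\sqrt n$ by Weyl's law. If $a\to0$ and
$r\to r_0$, then Propositions~\ref{prop:flat} and~\ref{prop:needle} give
\[
\lim_N\omega_n=\frac{\Omega_n(r_0)}{\Omega_1(r_0)}\sim\frac{n\pi}{\Omega_1(r_0)}.
\]
So either both sequences degenerate or neither does.
Lemma~\ref{lem:compact} excludes the second case. Since $\Omega_1$ is
strictly increasing on $[0,1/2]$, the limits of $r$ and $\wt r$ coincide.
Call this limit $r_0$.

\medskip
\textbf{Step 2: flat triangles with $0<r_0<1/2$.}
The difference $\log\Omega_n(r,m)-\log\Omega_n(\wt r,\wt m)$ is eventually
the same for all $n$ in any fixed range. Divide it by
$|r-\wt r|+|m-\wt m|>0$ and let $N\to\infty$. By \eqref{eq:dr} and the
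differentiated form of \eqref{eq:flat}, there are
$(\alpha,\beta)\ne(0,0)$ and $d$ with
\[
\alpha\,\frac{\sin2\Theta_n}{\Omega_n(r_0)}+\beta\cos^2\Theta_n=d
\quad\text{for all }n\ge1.
\]
By \eqref{eq:phase} and \eqref{eq:limit},
$\cos2\Theta_n=\sin\bigl(\pi r_0(2n+1)\bigr)+o(1)$. This has no limit as
$n\to\infty$, because $0<r_0<1/2$. Hence $\beta=0$, and then $d=0$. Taking
$n=1$ gives $\alpha=0$, a contradiction.

\medskip
\textbf{Step 3: flat triangles with $r_0=1/2$.}
Write $r=(1-\eta)/2$ and $\sigma=\eta^2$. The function $\Omega_n(r,m)$ is
even in $\eta$, so it is holomorphic in $\sigma$. We show that the two
ratios
\[
U=\log(\omega_2/\omega_1),\qquad W=\log(\omega_3/\omega_1)
\]
determine $(\sigma,m)$ for small $\sigma\ge0$ and $m>0$.

First let $m=0$. Put $x=\Omega_n(r)/2$, and let $x_n$ be its value at
$\sigma=0$. Then $\Theta_n=n\pi/2-\delta_n$, where
\[
\delta_n=\tfrac12\bigl(\Theta(x+\eta x)-\Theta(x-\eta x)\bigr)
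=\eta x\left(\Theta'(x)+\tfrac16\sigma x^2\Theta'''(x)+O(\sigma^2)\right).
\]
By \eqref{eq:phase}, $\Theta'(x_n)=1$. Equations \eqref{eq:dr} and
\eqref{eq:flat} become
\[
\partial_\sigma\log\Omega_n=\frac{(-1)^n\sin2\delta_n}{4\eta x(1-\sigma)},
\qquad
\partial_m\log\Omega_n=-\frac{1-\sigma}4\cos^2\left(\frac{n\pi}2-\delta_n\right).
\]
At $\sigma=0$ the first expression is $(-1)^n/2$. The second is $-1/4$ for
even $n$, and $0$ for odd $n$. Thus
\begin{equation}\label{eq:U}
U_\sigma=1+o(1),\qquad U_m=-\tfrac14+o(1)\quad\text{as }(\sigma,m)\to0.
\end{equation}
For odd $n$, \eqref{eq:phase} also gives $\Theta''(x_n)=1/x_n$ and
$\Theta'''(x_n)=-1/x_n^2$. Since $x=x_n(1-\sigma/2)+O(\sigma^2)$, we find
$\delta_n=\eta x\,(1-2\sigma/3+O(\sigma^2))$. Therefore, for odd $n$ and
$m=0$,
\[
\partial_\sigma\log\Omega_n=-\frac12-\frac\sigma6+\frac{x_n^2}3\sigma+O(\sigma^2),
\qquad
\partial_m\log\Omega_n=-\frac{x_n^2}4\sigma+O(\sigma^2).
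\]

Put $\Delta=x_3^2-x_1^2=j_{0,2}^2-j_{0,1}^2>0$. The expansion
\eqref{eq:flat} is uniform for complex $\sigma$ in a disc, so for $m>0$ we
obtain
\[
W_\sigma=\left(\frac\Delta3+o(1)\right)\sigma+O(m),\qquad
W_m(\sigma,m)=W_m(0,m)-\left(\frac\Delta4+o(1)\right)\sigma.
\]
Differentiating \eqref{eq:odd} gives $W_m(0,m)=-(C_0+o(1))m^{2/3}$, with
$C_0>0$.

By \eqref{eq:U}, two distinct points with the same value of $U$ are joined,
inside the rectangle that they span, by a level curve with
$\mathrm d\sigma/\mathrm dm=1/4+o(1)$. Along this curve,
\[
\frac{\mathrm dW}{\mathrm dm}
=-\left(\frac\Delta6+o(1)\right)\sigma-\bigl(C_0+o(1)\bigr)m^{2/3}<0.
\]
So $T_N$ and $\wt T_N$ are similar for large $N$, a contradiction.

\medskip
\textbf{Step 4: matching the scales of two needles.}
Now let $r_0=0$, $b\to b_0$ and $\wt b\to\wt b_0$. Put $\gamma=1$ if
$b_0<1/2$, and $\gamma=a^2+\tau^2$ if $b_0=1/2$. Define $\wt\gamma$
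likewise. By Proposition~\ref{prop:needle}, we may assume that
$(G-G(0))/\gamma$ and $(\wt G-\wt G(0))/\wt\gamma$ converge to functions $g$
and $\wt g$. Neither is a polynomial. In cases (a) and (b) the limit is
bounded and nonconstant on the negative axis, by Lemma~\ref{lem:half}. In
case (c) it has a singularity at $\xi=1$ or $\xi=4$.

Put $p_N=\wt\ell/\ell$. After exchanging the triangles if necessary, $p_N$
is bounded. By \eqref{eq:needle},
\begin{equation}\label{eq:F}
F_N(\xi)=G(\xi)-p_N\wt G(p_N^2\xi)
\end{equation}
is a level sequence, with the points $\xi=\ell^2j_{1,n}^2$.

Suppose $p_N\to0$, and let $n_0$ be the order of the zero of $\wt g$ at $0$.
In the Taylor series of $\wt G(p_N^2\xi)-\wt G(0)$, the terms of degree
greater than $n_0$ are negligible compared with the term of degree $n_0$.
After division by its supremum on the disc, a subsequence of this function
therefore tends to a nonconstant polynomial. That polynomial and $g$ are
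independent modulo constants, which contradicts Lemma~\ref{lem:level}.

So we may assume $p_N\to\wt p\in(0,\infty)$. If $\wt\gamma/\gamma$ tended to
$0$ or $\infty$, then $(F_N-F_N(0))/\max\{\gamma,\wt\gamma\}$ would have a
nonconstant limit. Hence $\gamma$ and $\wt\gamma$ are comparable. In
particular, $b_0$ and $\wt b_0$ are both less than $1/2$ or both equal to
$1/2$.

\medskip
\textbf{Step 5: needles with $b_0,\wt b_0<1/2$.}
Let $s,\varsigma$ and $\wt s,\wt\varsigma$ be the values at $b_0$ and
$\wt b_0$. Lemma~\ref{lem:level} applied to \eqref{eq:F} gives
\[
\varsigma\,g_s(\varsigma^2\xi)
-\wt p\,\wt\varsigma\,g_{\wt s}(\wt p^{\,2}\wt\varsigma^{\,2}\xi)=d
\]
near $\xi=0$, and hence for all $\xi\le0$. We use Lemma~\ref{lem:half}.
Letting $\xi\to-\infty$ gives $d=0$. Setting $\xi=0$ gives
$\varsigma=\wt p\,\wt\varsigma$. Strict monotonicity then gives $s=\wt s$.
Thus $b_0=\wt b_0$ and $\wt p=1$.

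Now write $F_N$ as the integral of the derivative of $p\,G(p^2\xi)$ along
the segment that joins the parameters of the two triangles. Here $G$ is
evaluated with $p\ell$ in place of $\ell$. We use the parameters
$(p\varsigma,s)$ if $b_0>0$, and $(p,m)$ if $b_0=0$. By
Proposition~\ref{prop:needle} and Cauchy's estimate, the two partial
derivatives converge, modulo constants, uniformly along the segment. If
their limits are independent modulo constants, then Lemma~\ref{lem:level}
shows that the triangles are similar, a contradiction.

For $b_0>0$, after rescaling $\xi$, a dependence would read
\[
\alpha\,\partial_\kappa\bigl(\kappa g_s(-\kappa^2)\bigr)
+\beta\,\partial_sg_s(-\kappa^2)=d,
\]
first for small $\kappa$ and then for all $\kappa>0$. By \eqref{eq:ds}, the
first term tends to $d$ as $\kappa\to\infty$. Integrating, we get
$\alpha g_s(-\kappa^2)\to d$, so $d=0$. Since $g_s(0)=1/2$ for all $s$,
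letting $\kappa\to0$ gives $\alpha=0$. Then $\beta=0$ by \eqref{eq:ds}.

For $b_0=0$, the two limits are $\Theta'(k)$ and $\cos^2\Theta(k)$, with
$k=\sqrt\xi$. Both are analytic for real $k$. As $k\to\infty$, the first is
nonconstant and tends to $1$, while the second has no limit. So they are
independent modulo constants.

\medskip
\textbf{Step 6: needles with $b_0=\wt b_0=1/2$.}
Write $G(\xi;a,\sigma)$ to show the parameters, where now $\sigma=\tau^2$.
Assume $a^2/\gamma\to\chi\in[0,1]$, and set
\[
H_N(\xi;p,q)=\frac p\gamma\bigl(G(p^2\xi;pa,\gamma q)-G(0;pa,\gamma q)\bigr).
\]
By Proposition~\ref{prop:needle}(c), $H_N$ converges, together with its
derivatives in $p$ and $q$, to
\begin{equation}\label{eq:H}
H(\xi;p,q)=2p^3\xi\bigl(q\,\So(p^2\xi)+\chi p^2\,\Se(p^2\xi)\bigr).
\end{equation}
The two triangles correspond to points $P_N=(1,\sigma/\gamma)$ and
$\wt P_N=(p_N,\wt\sigma/\gamma)$. By Step 4, we may assume that these
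converge to points $P,\wt P$, at each of which $p>0$, $q\ge0$ and
$q+\chi p^2>0$. The sequence $H_N(\cdot;P_N)-H_N(\cdot;\wt P_N)$ is level.
Since $H$ vanishes at $\xi=0$, we get $H(\cdot;P)=H(\cdot;\wt P)$.

Continue $H/(2\xi)$ along the positive axis. Its first singularity has the
form $e\,(\xi_*-\xi)^{-1/2}$, where
\begin{equation}\label{eq:sing}
(\xi_*,e)=\begin{cases}
(p^{-2},\ p^2q)&\text{if }q>0,\\
(4p^{-2},\ \chi p^4/16)&\text{if }q=0.
\end{cases}
\end{equation}
The derivatives $H_p$ and $H_q$ are independent modulo constants. Indeed,
$H_q$ has a singularity of order $-1/2$ at $\xi=p^{-2}$. At that point $H_p$
has a singularity of order $-3/2$ if $q>0$. If $q=0$, then $H_p$ is regular
there and is nonconstant.

If the second coordinates of $P$ and $\wt P$ are both positive or both zero,
then \eqref{eq:sing} gives $P=\wt P$. Integrating along the segment from
$P_N$ to $\wt P_N$ and applying Lemma~\ref{lem:level}, we get $P_N=\wt P_N$.
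The triangles are then similar, a contradiction.

In the remaining case we may assume, after exchanging the triangles if
necessary, that $P=(1,0)$. Then $\chi=1$, and \eqref{eq:sing} gives
$\wt P=(1/2,1/4)$. Put $\theta=\pi a$. The triangles $T_\theta$ and
$T_\theta^+$ correspond to the points
\[
I_N=(1,0),\qquad I_N^+=\left(\frac12,\frac{a^2}{4\gamma}\right)\to\wt P.
\]
Any fixed number of their eigenvalues agree for large $N$; see
\eqref{eq:count} below, which does not use the present theorem. Hence
\[
\bigl(H_N(\cdot;P_N)-H_N(\cdot;I_N)\bigr)
-\bigl(H_N(\cdot;\wt P_N)-H_N(\cdot;I_N^+)\bigr)
\]
is level. Integrate along the two segments. This writes the sequence as a
combination of three functions that converge to $H_q(\cdot;P)$,
$H_p(\cdot;\wt P)$ and $H_q(\cdot;\wt P)$. The coefficients are
$\sigma/\gamma$ and the two coordinates of $I_N^+-\wt P_N$. The first limit
is singular at $\xi=1$. The other two are regular for $\xi<4$ and are
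independent. By Lemma~\ref{lem:level}, $P_N=I_N$ and $\wt P_N=I_N^+$ for
large $N$.

Thus $T_N$ is similar to $T_\theta$ and $\wt T_N$ is similar to
$T_\theta^+$. The two scale factors are equal, because
$\mu_2(T_\theta)=\mu_2(T_\theta^+)$. So $\wt T_N$ is congruent to the half
of $T_N$. This last contradiction proves the theorem.
\end{proof}

\section{Isosceles triangles and their halves}\label{sec:halves}

Let $\mu_A(T_\theta)$ be the lowest antisymmetric eigenvalue of $T_\theta$,
and put
\[
n(\theta)=\#\{k:\mu_k(T_\theta^+)\le\mu_A(T_\theta)\}.
\]
The spectrum of $T_\theta$ is the union of the spectrum of $T_\theta^+$ and
the antisymmetric spectrum. Therefore $T_\theta$ and $T_\theta^+$ have the
same first $N$ eigenvalues if and only if $N\le n(\theta)$. We claim that
\begin{equation}\label{eq:count}
n(\theta)=\frac{1+o(1)}\theta\quad\text{as }\theta\downarrow0.
\end{equation}
Use polar coordinates at the apex, with $|\varphi|<\theta/2$. The map
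\[
(\varrho,\varphi)\mapsto
\left(\varrho\,\frac{\cos(\theta/2)}{\cos\varphi},\ \varphi\right)
\]
sends the unit sector onto $T_\theta$. It commutes with the reflection and
has differential $I+O(\theta)$. By the min--max principle, it changes every
eigenvalue in each symmetry class by a factor $1+O(\theta)$, uniformly in
the index. Let $\nu=\pi/\theta$. The lowest antisymmetric eigenvalue of the
sector is the square of the first positive zero of $J_\nu'$, which is
$(1+o(1))\nu^2$. The symmetric eigenvalues below $4\nu^2$ are $0$ and the
numbers $j_{1,k}^2$ in that range. Since $j_{1,k}\sim k\pi$, this proves
\eqref{eq:count}.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
For $\theta>\pi/3$, the first positive eigenvalue of $T_\theta$ is simple
and its eigenfunction is antisymmetric \cite{LSmin}. Thus $n(\theta)=1$ in
this range. By continuity of the eigenvalues, $n(\theta)$ is therefore
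bounded on every interval $[\theta_0,\pi)$. Together with
Theorem~\ref{thm:main}, this gives the last assertion.

Let $\theta$ be so small that $n(\theta)\ge N_0$. By Theorem~\ref{thm:main},
the only other triangle that shares $N_0$ eigenvalues with $T_\theta$ is
$T_\theta^+$. The right triangle $T_\theta^+$ is the half of exactly two
isosceles triangles, $T_\theta$ and $T_{\pi-\theta}$. The second is excluded
because $n(\pi-\theta)=1$. Hence
$\NN(T_\theta)=\NN(T_\theta^+)=n(\theta)+1$, and \eqref{eq:count} completes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
We first show that, for small $\theta$, the map
$T\mapsto(\mu_2,\mu_3,\mu_4)$ is a local diffeomorphism at $T_\theta^+$.
This triangle has $\tau=a=\theta/(2\pi)$. Take any sequence
$\theta\downarrow0$, and form the functions $H_N$ of Step 6 with
$T_\theta^+$ as the base triangle. Then $\chi=1/2$, and the base point is
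$(p,q)=(1,1/2)$.

Consider the first and second divided differences of $H_N$ at the points
$a^2j_{1,n}^2$, $n=1,2,3$. By \eqref{eq:needle}, this pair is an invertible
affine function of
$\bigl(\log(\omega_2/\omega_1),\log(\omega_3/\omega_1)\bigr)$. It converges,
with its derivatives in $(p,q)$, to the pair of Taylor coefficients of $\xi$
and $\xi^2$ in \eqref{eq:H}. Let $O_l$ and $E_l$ be the sums of $\nu^{-l}$
over the odd and the even positive integers. These coefficients are
\[
2p^3(qO_5+\chi p^2E_5)\qquad\text{and}\qquad p^5(qO_7+\chi p^2E_7).
\]
Their Jacobian with respect to $(q,p)$ at the base point is
\[
2O_5O_7+7O_5E_7-5O_7E_5>0,
\]
since $O_5=31E_5$. Adding the dilation parameter proves the claim.

By \eqref{eq:count}, $T_\theta$ and $T_\theta^+$ have the same
$\mu_2,\mu_3,\mu_4$ for small $\theta$. Choose a neighborhood of
$T_\theta^+$ whose members all have area less than $3/4$ of that of
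$T_\theta$. Its image under $(\mu_2,\mu_3,\mu_4)$ is a neighborhood of the
common triple. By continuity, every triangle close enough to $T_\theta$
shares its triple with a member of this neighborhood, which has smaller
area. Among these triangles there are some that are neither isosceles nor
right-angled. Hence $N_0\ge5$.
\end{proof}

\appendix
\section{Integration formulas on the strip}\label{app}

We prove Lemma~\ref{lem:K}. Put $\epsilon=|c|$ in chart I and
$\epsilon=|a|+|\tau|$ in chart II. The function $h$ in \eqref{eq:h} has only
logarithmic singularities and decays like $e^{-|x|}$. Therefore
\[
V=\rho_0(2h+2h^2)+O(\epsilon^3)\quad\text{in the norm }\|\cdot\|_*.
\]
Orthogonality of the cosines gives
\[
\overline h=0,\qquad
2\,\overline{h^2}=\sum_{\nu\ge1}h_\nu^2e^{-2\nu|x|}.
\]
Thus $\|V\|_*=O(\epsilon)$ and $\|\overline V\|_*=O(\epsilon^2)$. By
\eqref{eq:K}, $K_{il}=O(\epsilon^2)$.

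In chart I, the second term in \eqref{eq:K} is $O(|\Lambda||c|^2)$. As
$(a,b,\Lambda)\to0$, we have $\rho_0\to1$, $\phi_0\to1$ and $\phi_1\to x$.
Dominated convergence gives
\[
\frac{K_{00}}{c^2}\to\sum_{\nu\ge1}\frac1{\nu^2}\int_\RR e^{-2\nu|x|}\dd x=\zeta(3),
\qquad
\frac{K_{11}}{c^2}\to\sum_{\nu\ge1}\frac1{\nu^2}\int_\RR x^2e^{-2\nu|x|}\dd x
=\frac{\zeta(5)}2.
\]

In chart II, the reflection $y\mapsto\pi-y$ reverses the sign of $\tau$, so
$K_{00}$ is even in $\tau$. As $a\to0$ we may replace $\rho_0$ by $1$ and
$\phi_0$ by $\cos kx$, where $k^2=\Lambda$. The resulting error in
\eqref{eq:K} is $o(\epsilon^2)$. The first term becomes
\[
\sum_{\nu\ge1}h_\nu^2\int_\RR e^{-2\nu|x|}\cos^2kx\dd x
=\sum_{\nu\ge1}h_\nu^2\left(\frac1{2\nu}+\frac\nu{2(\nu^2+\Lambda)}\right).
\]
In the second term only $2h$ contributes, and it has zero slice averages.
Put $\kappa_\nu=\sqrt{\nu^2-\Lambda}$. The decaying solution of
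$-v''+\kappa_\nu^2v=e^{-\nu|x|}\cos kx$ is
\[
v_\nu(x)=\frac{e^{-\nu|x|}\sin k|x|}{2\nu k}
+\frac{e^{-\kappa_\nu|x|}}{2\nu\kappa_\nu}.
\]
Using $(\nu+\kappa_\nu)^2+k^2=2\nu(\nu+\kappa_\nu)$, we find that the second
term becomes
\[
2\Lambda\sum_{\nu\ge1}h_\nu^2\int_\RR v_\nu(x)\,e^{-\nu|x|}\cos kx\dd x
=\sum_{\nu\ge1}h_\nu^2
\left(\frac\Lambda{2\nu(\nu^2+\Lambda)}+\frac\Lambda{\nu^2\kappa_\nu}\right).
\]
Adding the two sums gives
\[
K_{00}=\sum_{\nu\ge1}h_\nu^2
\left(\frac1\nu+\frac\Lambda{\nu^2\sqrt{\nu^2-\Lambda}}\right)+o(\epsilon^2).
\]
Substituting $h_\nu$ from \eqref{eq:h} completes the proof. As a check, the
term $2a^3t\bigl(\tau^2\So(a^2t)+a^2\Se(a^2t)\bigr)$ that this produces in
\eqref{eq:needle}, with $t=j_{1,n}^2$, has the same value at
$(a,\tau)=(a_0,0)$ and at $(a_0/2,a_0/2)$. These are the parameters of an
isosceles triangle and its half.

\end{document}
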